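\documentclass[11pt]{amsart}
\usepackage{lmodern}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\BC}{\mathbb{C}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BR}{\mathbb{R}}
\newcommand{\BT}{\mathbb{T}}
\newcommand{\BU}{\mathbb{U}}
\newcommand{\BY}{\mathbb{Y}}
\newcommand{\CD}{\mathcal{D}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\CN}{\mathcal{N}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CP}{\mathcal{P}}
\newcommand{\CU}{\mathcal{U}}
\newcommand{\CX}{\mathcal{X}}
\newcommand{\CY}{\mathcal{Y}}
\newcommand{\MD}{M_{\mathrm{Dol}}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\IC}{\mathrm{IC}}
\newcommand{\IH}{\mathrm{IH}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\Rep}{\mathrm{Rep}}
\newcommand{\Loc}{\mathrm{Loc}}
\newcommand{\git}{/\!\!/}
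\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\wt}{wt}

\begin{document}
\title[P=W for Hitchin fibers of reductive groups]{The P=W identity for the Hitchin fibers of a reductive group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider the Hitchin system of any connected reductive group, in any degree, on a curve of genus $g\geq 2$. We show that each of its fibers is homotopy equivalent to an affine variety, and that the weight filtration on the intersection cohomology of this variety is the perverse filtration. The $P=W$ theorem for $\GL_n$ is the case of the zero fiber in coprime degree. The main step is the construction of an Euler vector field along each fiber of a non-archimedean Hitchin map.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents
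\setcounter{section}{-1}

\section{Introduction}

Varieties are complex and cohomology is rational, unless we say otherwise.

\subsection{P=W and Hitchin fibers}
This paper extends the $P=W$ theorem from the total space of the $\GL_n$ Hitchin system to every fiber of the Hitchin system of an arbitrary reductive group.

Fix a connected nonsingular projective curve $C$ of genus $g\geq2$, a connected reductive group $G$, and $d\in\pi_1(G)$. Let $\MD$ be the moduli space of semistable $G$-Higgs bundles of degree $d$. It is connected, usually singular, and has a proper surjective Hitchin map
\[
h:\MD\to A,\qquad \dim A=r,\quad \dim\MD=2r .
\]
Scaling the Higgs field by $t>0$ acts on $\MD$ and on $A$; we write $t\cdot$ for both actions. Non-abelian Hodge theory gives a homeomorphism $\Psi:\MD\to M_B$ onto a connected component of the character variety
\[
\Big\{(A_j,B_j)\in G^{2g}:\ \prod_j[A_j,B_j]=\zeta\Big\}\git G .
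\]
Here $\zeta$ is a central element of finite order determined by $d$, viewed as the monodromy around a point $x_0\in C$. We refer to \cite{Fa,Si94,GO} for these facts.

We normalize intersection complexes to be $\BQ$ on the nonsingular locus. For an open set $Q\subset A$, the \emph{perverse filtration} is
\[
P_k\IH^m(h^{-1}(Q)):=\mathrm{Im}\left\{H^m(Q,{}^{p}\tau_{\leq k+r}Rh_*\IC)\to \IH^m(h^{-1}(Q))\right\}.
\]
The following was conjectured by de Cataldo--Hausel--Migliorini \cite{dCHM}.

\begin{thm}[Maulik--Shen \cite{MS}]\label{MSthm}
For $G=\GL_n$ and $\gcd(n,d)=1$, the map $\Psi$ identifies $P_kH^m(\MD)$ with $W_{2k}H^m(M_B)=W_{2k+1}H^m(M_B)$.
\end{thm}

Other proofs were given in \cite{HMMS,MSY}. The theorem has since been extended to $\mathrm{SL}_n$ in all ranks \cite{OAI}, and by Su \cite{Su} to reductive groups on punctured curves with generic monodromy. A preprint of Fu treats intersection cohomology for compact curves; see \cite[Section 1.8]{HS2}.

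These results concern the whole moduli space, which retracts onto $h^{-1}(0)$. The other fibers have perverse filtrations too. If $Q$ is a small ball around $a\in A$, then $\IH^*(h^{-1}(Q))$ is the stalk of $Rh_*\IC$ at $a$. It equals $H^*(h^{-1}(a))$ when $\MD$ has only quotient singularities along the fiber. A Betti counterpart of this filtered space has been proposed in several settings \cite{STZ,DMS,Tr}; see also the survey \cite{Shen}. Dancso--McBreen--Shende \cite{DMS} established such a comparison for the spaces attached to nodal spectral curves, using the varieties of \cite{BK}. Huang--Su \cite{HS1,HS2} compared nonsingular fibers with tori at the boundary of $M_B$, in their proof of the geometric $P=W$ conjecture.

Our main result places no condition on the group, the degree, or the spectral curve.

\begin{thm}\label{main}
To every $a\in A$ is canonically attached a normal affine variety $X_a$ of dimension $2r$. For every sufficiently small ball $Q$ around $a$ and all $t\gg0$, there is a holomorphic open embedding of $\Psi(h^{-1}(t\cdot Q))\subset M_B$ into $X_a$. Its composition $\varphi:h^{-1}(Q)\to X_a$ with $x\mapsto\Psi(t\cdot x)$ has the following properties.
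\begin{enumerate}
\item[(i)] It restricts to a homotopy equivalence $h^{-1}(a)\to X_a$.
\item[(ii)] It induces an isomorphism on intersection cohomology, and for all $k,m$,
\[
P_k\IH^m(h^{-1}(Q))=\varphi^*W_{2k}\IH^m(X_a)=\varphi^*W_{2k+1}\IH^m(X_a).
\]
\end{enumerate}
For $a=0$ we have $X_0=M_B$, and the embedding is the inclusion.
\end{thm}

For $a=0$, scaling identifies the filtered spaces $\IH^*(h^{-1}(Q))$ and $\IH^*(\MD)$. Thus Theorem \ref{main} contains Theorem \ref{MSthm} and its version for intersection cohomology. Our proof uses neither.

\begin{cor}
Let $a\in A$.
\begin{enumerate}
\item[(i)] There is a class in $H^2(X_a)$ whose $i$-th power induces isomorphisms $\mathrm{Gr}^W_{2r-2i}\IH^m(X_a)\simeq\mathrm{Gr}^W_{2r+2i}\IH^{m+2i}(X_a)$ for all $i\geq 0$ and $m$.
\item[(ii)] If $\MD$ has only quotient singularities along $h^{-1}(a)$, then the perverse filtration on $H^*(h^{-1}(a))$ is multiplicative.
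\end{enumerate}
\end{cor}

Indeed, (i) is relative hard Lefschetz transported by $\varphi$. In (ii) the map $H^*(X_a)\to\IH^*(X_a)$ is an isomorphism, and the weight filtration is multiplicative.

\subsection{Idea of the proof}
The argument has four steps.

\begin{enumerate}
\item[Step 1.] \emph{The non-archimedean Hitchin map.} As $t\to\infty$, the maps $t^{-1}\cdot h$ converge to a map from the Berkovich space of $M_B$ to $A$. The variety $X_a$ is the reduction of its fiber over $a$. The limit map comes from the theory of harmonic maps to buildings \cite{Pa,KNPS,Mo,SS}, and appears on the logarithmic boundary in \cite[Theorem B]{HS1}. Section 1 constructs it in the form we need.

\item[Step 2.] \emph{Linearization.} Each fiber carries a vector field which multiplies every function, to leading order, by its growth rate. In Section 2 we use its flow to identify large open subsets of $X_a$ with neighborhoods of Hitchin fibers.

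\item[Step 3.] \emph{Nearby cycles.} A Frobenius element of the Betti side acts on the complex $Rh_*\IC$. In Section 3 we bound its weights from below using torus actions on the $X_a$, and from above by duality. This is modeled on Ng\^o's support inequality \cite{Ngo}.

\item[Step 4.] \emph{The Euler field.} In Section 4 we construct the vector field of Step 2. We describe the fiber by flags, in the manner of Deligne's Stokes filtrations, and then use Poincar\'e duality as in Goldman's construction of Hamiltonian flows \cite{Go}. This field is what allows us to treat singular moduli spaces.
\end{enumerate}

\section{The non-archimedean Hitchin map}

In this section we construct the limit of the Hitchin map, define $X_a$, and state the structure theorem (Theorem \ref{structure}) on which the rest of the proof depends.

\subsection{Spectral norms}
Choose representations $\rho_j$ of $G$, one of them faithful, whose characteristic polynomials generate $\BC[\mathfrak g]^G$. Put $\rho=\bigoplus_j\rho_j^{\oplus N^j}$ with $N>\max\dim\rho_j$. The eigenvalue multiplicities of $\rho$ determine those of each $\rho_j$. So $\rho:G\hookrightarrow\GL_n$ induces a finite injective map from $A$ to $A_n=\bigoplus_{k=1}^nH^0(C,K_C^{k})$, and we regard $A$ as a closed subset of $A_n$.

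For $a\in A_n$, let $\Delta\subset C$ consist of $x_0$ and the points over which the reduced spectral curve is not \'etale. Locally on $C\setminus\Delta$ the polynomial $a$ has holomorphic $1$-forms $\lambda_1,\dots,\lambda_n$ as its zeros, listed with multiplicity.

A \emph{valued field} will mean a complete algebraically closed non-archimedean field with value group $\BR_{>0}$. Let $L$ be a rank $n$ local system over such a field on $C\setminus S$, where $S\supset\Delta$ is finite. A \emph{spectral norm of type $a$} is a family of norms on the fibers of $L$ such that, near each point, some flat basis satisfies
\[
\Big|\sum_l c_le_l\Big|_z=\max_l|c_l|e^{f_l(z)},\qquad df_l=-2\re\lambda_l .
\]
We call such a basis \emph{split}. Spectral norms extend to larger valued fields. The functions $\log|s|_z$, for nonzero flat sections $s$, are uniformly Lipschitz, because the $\lambda_l$ are bounded.

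\begin{lem}\label{two}
Two spectral norms on $L$ have the same type. Near each point, some basis is split for both, with the same forms $\lambda_l$.
\end{lem}

\begin{proof}
Let $u_k(z)$ be the logarithm of the operator norm of the identity of $\Lambda^kL_z$, from the first norm to the second. It is bounded, and locally it is a maximum of finitely many harmonic functions. So it extends to a subharmonic function on $C$, and is constant.

Write the identity as a matrix in split bases near $z_0$. The logarithmic norm of a nonzero entry is harmonic and at most $u_1$. An entry attaining $u_1$ at $z_0$ therefore attains it on a neighborhood. In particular its row and its column have the same form $\lambda_l$. The row and column operations with this entry as pivot are isometries on the whole neighborhood, so the new bases are split. The remaining block has constant logarithmic norm $u_2-u_1$, and we continue in the same way.
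\end{proof}

\begin{lem}\label{sub}
Let $L$ have a spectral norm and a filtration by local subsystems. Near each point there is a split basis adapted to the filtration. In particular the semisimplification of $L$ has a spectral norm of the same type.
\end{lem}

\begin{proof}
Let $L'\subset L$ be a subsystem and $s$ a local generator of $\det L'$. The function $\log|s|_z$ is subharmonic, and its differential is a globally defined bounded form. By Stokes' theorem its Laplacian has total mass zero, so it is harmonic. Hence a Pl\"ucker coordinate of $s$ of largest norm at $z_0$, say the one indexed by $I$, has largest norm near $z_0$.

Consider the basis $e_l+\sum_{p\notin I}c_{pl}e_p$, $l\in I$, of $L'$. The $c_{pl}$ are ratios of Pl\"ucker coordinates, so $|c_{pl}e_p|_z\leq|e_l|_z$ near $z_0$. Together with the $e_p$, $p\notin I$, it is thus a split basis of $L$. For a longer filtration, repeat the argument inside $L'$.
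\end{proof}

\subsection{Limits of harmonic metrics}
A point $x\in\MD$ has a harmonic reduction to a maximal compact subgroup $G_c$, which we may assume to lie in $\mathrm U(n)$. Through $\rho$ it gives a Higgs field $\theta$ on a Hermitian vector bundle. The flat connection of $\Psi(x)$ is $\nabla=\nabla_0+\theta+\theta^\dagger$, where $\nabla_0$ is the Chern connection plus a fixed skew-Hermitian form on $C\setminus\{x_0\}$ with values in the center of $\mathfrak g$.

Embed $M_B$ in an affine space, and put $\|a\|=\max_k|a_k|^{1/k}$. Then
\begin{equation}\label{size}
1+\sup|\theta|\ \asymp\ 1+\|h(x)\|\ \asymp\ \log(e+|\Psi(x)|).
\end{equation}
The first comparison is Simpson's estimate \cite{Si90}; see also \cite[Section 2]{Mo}. It bounds the monodromy, and hence the third quantity. Conversely, the smallest norm of a representation in the closed orbit over a point of $M_B$ is a continuous semialgebraic function, so it grows polynomially. If $|\Psi(x)|\leq e^t$ with $t\geq1$, there is therefore an equivariant map to $G/G_c$ with Lipschitz constant $O(t)$. Since the harmonic map minimizes energy, $\|\theta\|_{L^2}=O(t)$, and so $\|h(x)\|=O(t)$.

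Let $\CU$ be an ultrafilter on a set of pairs $(x,t)$, along which $t\to\infty$ and $t^{-1}\cdot h(x)\to a$. In the ultrapower of $\BC$, the elements of size $e^{O(t)}$ form a henselian valuation ring $\CO_\CU$. Its residue field $K_\CU$ is a valued field for $|c|=\lim_\CU|c|^{1/t}$. By (\ref{size}), flat sections of size $e^{O(t)}$ give in the same way a rank $n$ local system $L_\CU$ over $K_\CU$, with norms $\lim_\CU|s(z)|^{1/t}$ whose logarithms are uniformly Lipschitz.

\begin{prop}\label{wkb}
These norms form a spectral norm of type $a$ on $C\setminus\Delta$.
\end{prop}

\begin{proof}
This is a form of asymptotic decoupling \cite{Mo,SS}. We include a proof, since the spectral curve may be nonreduced.

Work in a coordinate disc disjoint from $\Delta$, which we shrink as needed, and write $\theta=t\eta\,dz$. Then $\eta$ is bounded, and its eigenvalues cluster around the distinct functions $\lambda_i/dz$. The projectors $\pi_i$ onto the clusters are polynomials in $\eta$ with bounded holomorphic coefficients. For any such polynomial $s$, Hitchin's equation gives
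\begin{equation}\label{bochner}
\partial_z\partial_{\bar z}|s|^2=|\nabla_{0,z}s|^2+t^2|[\eta^\dagger,s]|^2\ \asymp\ |\nabla s|^2 .
\end{equation}

Take $s=\pi_i$, and put $u=|\pi_i|^2-\operatorname{rk}\pi_i=\frac12|\pi_i-\pi_i^\dagger|^2$. We have
\[
|\pi_i-\pi_i^\dagger|\leq|[\pi_i^\dagger,\pi_i]|=O(|[\eta^\dagger,\pi_i]|),
\]
so $\partial_z\partial_{\bar z}u\geq ct^2u$ with $c>0$. As $u$ is bounded, the maximum principle makes it exponentially small in $t$ on a smaller disc. Integrating (\ref{bochner}) against a cutoff function shows that $\int|\nabla\pi_i|^2$ is exponentially small.

Taking $s=\eta$ gives $\int|[\eta^\dagger,\eta]|^2=O(t^{-2})$. Normal matrices are semisimple, so $\eta-\sum(\lambda_i/dz)\pi_i$ tends to zero in measure. Its squared norm is bounded, and is subharmonic by (\ref{bochner}). Hence it tends to zero locally uniformly.

By Fubini's theorem, $\int|\nabla\pi_i|$ is exponentially small on all horizontal and vertical lines outside a set of measure $o(1)$. Call these lines good, and fix a base point on a good horizontal line near the center. Consider a path from the base point along this line and then along a good vertical one. The connection $\nabla'=\sum\pi_i\nabla\pi_i$ preserves the images of the $\pi_i$. Along the path, a $\nabla'$-parallel section in the image of $\pi_i$ changes its norm by the factor
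\[
\exp\Big(-2t\re\int\lambda_i+o(t)\Big).
\]
On a disc of radius $\varrho$, both parallel transports and their inverses have norm $e^{O(\varrho t)}$. For small $\varrho$, the transports of $\nabla$ and $\nabla'$ therefore differ by a relative error $o(1)$.

Since the $\pi_i$ are bounded, orthonormal bases of their images at the base point give a basis of $L_\CU$ which satisfies the required formula at the ends of our paths. Every point of the disc is within $o(1)$ of such an end, and the Lipschitz bound completes the proof.
\end{proof}

Let $k\subset\BC$ be a field of definition of $M_B$, with the trivial absolute value. Let $M_{B,k}^\an$ be the Berkovich space of multiplicative seminorms on $k[M_B]$. We omit $k$ when $k=\BC$. A net of pairs $(y,t)\in M_B\times[1,\infty)$ with $t\to\infty$ \emph{converges} to $\xi$ if $|f(y)|^{1/t}\to|f|_\xi$ for all $f\in k[M_B]$.

\begin{prop}\label{han}
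There is a continuous proper map $h^\an:M_{B,k}^\an\to A$ such that $t^{-1}\cdot h(\Psi^{-1}y)\to h^\an(\xi)$ whenever $(y,t)$ converges to $\xi$. If a local system representing $\xi$ has a spectral norm, its type is $h^\an(\xi)$.
\end{prop}

\begin{proof}
Every $\xi$ is the limit of a net, by \cite[Theorem C]{Jo} and the surjectivity of $M_B^\an\to M_{B,k}^\an$. Along it $t^{-1}\cdot h$ is eventually bounded, by (\ref{size}). By Proposition \ref{wkb}, each cluster point of $t^{-1}\cdot h$ is the type of a spectral norm on a local system representing $\xi$. Two local systems representing $\xi$ have the same semisimplification over a common extension field. So Lemmas \ref{two} and \ref{sub} show that the type depends only on $\xi$.

Thus $t^{-1}\cdot h$ has a limit at every $\xi$, and the limit function is then continuous. Properness follows from (\ref{size}).
\end{proof}

\subsection{Euler fields}\label{affinoid}
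We use affinoid algebras $R$ over the trivially valued field $\BC$. These are the quotients of the completions $\BC\{x\}_w$ of polynomial rings, in which $x_i$ has norm $e^{w_i}$ with $w_i\in\BR$. For reduced $R$, let $\deg f$ be the logarithm of the spectral norm of $f$, and let $\gr R$ be the associated $\BR$-graded ring.

Let $K$ be the Novikov field of series $\sum c_sT^s$ with $c_s\in \BC$, real exponents tending to $+\infty$, and $|T|=e^{-1}$. The $T^s$ form an orthogonal basis of $K$, and $R\widehat\otimes K$ is strictly affinoid with reduction $\gr R$. We use the following standard facts, all of which can be checked over $K$.

\begin{enumerate}
\item[(A)] The ring $\gr R$ is reduced and finitely generated. Lifts of homogeneous generators give a surjection $\BC\{x\}_w\to R$ whose quotient norm is the spectral norm. A closed immersion induces a finite morphism of reductions \cite[6.3--6.4]{BGR}.
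\item[(B)] Suppose the integral points of a reductive group $H$ act analytically on $R$. The Reynolds operator does not increase norms, so the generators in (A) may be chosen to span a representation. Hence $R^H$ is affinoid, $\gr(R^H)=(\gr R)^H$, and the map on spectra is surjective.
\item[(C)] A morphism from a normal affinoid to a normal space of the same pure dimension, injective on $K$-points, is the embedding of an affinoid domain. Indeed it is finite on local rings, of degree one because the characteristic is zero, and so a local isomorphism \cite[7.3.3, 8.2.1]{BGR}.
\end{enumerate}

An \emph{Euler field} of $R$ is a continuous $\BC$-linear derivation $\delta$ such that
\[
\deg\big(\delta f-(\deg f)f\big)<\deg f\qquad\text{for all }f\neq0 .
\]

\begin{thm}[Structure of the fibers]\label{structure}
Let $a\in A$.
\begin{enumerate}
\item[(i)] The fiber $B_a=(h^\an)^{-1}(a)$ is an affinoid domain in $M_B^\an$.
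\item[(ii)] The algebra $\CO(B_a)$ has an Euler field.
\item[(iii)] For every loop $\gamma$ on the normalization of the reduced spectral curve, $\gr\CO(B_a)$ has a homogeneous unit of degree $l\re\int_\gamma\lambda$ for some integer $l\neq0$. Here $\lambda$ is the tautological form of $T^*C$.
\end{enumerate}
\end{thm}

We define
\[
X_a:=\Spec\gr\CO(B_a).
\]
By (\ref{size}), $B_0$ is the set where all regular functions have absolute value at most $1$. So $X_0=M_B$, with the trivial grading and $\delta=0$.

In Sections 2 and 3 we deduce Theorem \ref{main} from Theorem \ref{structure}. The latter is proven in Section 4.

\section{Linearization}

In this section we construct $\varphi$, and prove all of Theorem \ref{main} except the equality of filtrations. We fix $a$ and write $X=X_a$.

\subsection{An algebraic model}

\begin{lem}\label{model}
There are an \'etale morphism $\pi:Y\to M_B$, a closed embedding $Y\subset\BC^N$ with ideal $I$, and weights $w\in\BR^N$ such that:
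\begin{enumerate}
\item[(i)] $\pi$ maps the domain $\{|x_i|\leq e^{w_i}\}\subset Y^\an$ isomorphically onto $B_a$;
\item[(ii)] the top weight parts of the elements of $I$ generate the ideal of a closed embedding $X\subset\BC^N$;
\item[(iii)] $I$ is preserved by a vector field $\delta=\sum(w_ix_i+p_i(x))\partial_{x_i}$, where each $p_i$ is a polynomial with all monomials of weight $<w_i$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $R$ be the algebra of a large Weierstrass domain containing $B_a$, and write $\CO(B_a)=R\{z_1,\dots,z_l\}/J$. Since $B_a$ is a domain, $J/J^2$ is free on $dz_1,\dots,dz_l$. Lifts of this basis cut out $B_a$ together with other connected components, and we remove the latter by inverting one function. This presents $\CO(B_a)$ by as many equations as variables, with invertible Jacobian.

By Newton's lemma the algebra is unchanged if we replace the equations by nearby polynomials over $\BC[M_B]$; compare \cite[Proposition 1.7.1]{Hu}. Let $Y$ be the locus where these polynomials vanish and their Jacobian does not. Then $B_a$ is a Weierstrass domain in $Y^\an$, and $\BC[Y]$ is dense in $\CO(B_a)$.

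Choose generators $x_i$ of $\BC[Y]$ which include the previous coordinates and whose leading terms generate $\gr\CO(B_a)$. Put $w_i=\deg x_i$, or take $w_i$ very negative if $x_i$ vanishes on $B_a$. This gives (i). The kernel of $\BC\{x\}_w\to\CO(B_a)$ is the closure of $I$, so (A) gives (ii). It also shows that an element of $\BC[Y]$ of degree $<c$ is represented by a polynomial of weight $<c$.

The continuous derivations of $\CO(B_a)$ form the module $\CO(B_a)\otimes\mathrm{Der}\,\BC[Y]$. So we can approximate the Euler field by an algebraic vector field with $\deg(\delta x_i-w_ix_i)<w_i$. This gives (iii).
\end{proof}

\subsection{The flow}
We write $e^{tw}$ for the diagonal matrix with entries $e^{tw_i}$.

\begin{prop}\label{flow}
There are $\varepsilon_0,\kappa>0$ and, for $t\gg0$, holomorphic open embeddings $\Theta_t:\{|\xi|<2e^{\varepsilon_0t}\}\to\BC^N$ such that
\[
|\Theta_t(\xi)-\xi|=O(e^{-\kappa t}),\qquad \Theta_t(\xi)\in X\iff e^{tw}\xi\in Y .
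\]
The maps $e^{tw}\Theta_te^{-tw}$ are restrictions of a single holomorphic map $\Theta$.
\end{prop}

\begin{proof}
Write a trajectory of $\delta$ as $e^{sw}\xi(s)$. By Lemma \ref{model}(iii),
\[
\xi'(s)=e^{-sw}p(e^{sw}\xi)=O\big(e^{-2\kappa s}(1+|\xi|)^D\big)
\]
for some $\kappa>0$ and $D\geq1$. Put $\varepsilon_0=\kappa/D$. If $|\xi(t)|<3e^{\varepsilon_0t}$, the solution exists for all $s\geq t$ and moves by $O(e^{-\kappa t})$. Set $\Theta_t(\xi(t))=\xi(\infty)$. This map is holomorphic, and Cauchy's estimates show that it is an embedding on the smaller ball. The last assertion holds because $\delta$ does not depend on time.

Choose generators $F_j$ of $I$, of weights $d_j$, such that every $F\in I$ is a sum $\sum q_jF_j$ with no term of larger weight than $F$. Dehomogenizing a Gr\"obner basis of the homogenization of $I$ gives such generators. Their top weight parts define $X$. Since $\delta F_j-d_jF_j\in I$ has weight $<d_j$, the vector
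\[
u(s)=\big(e^{-d_js}F_j(e^{sw}\xi(s))\big)_j
\]
satisfies a linear equation $u'=M(s)u$ with $M(s)$ decaying exponentially. Hence $u(t)=0$ if and only if $u(\infty)=0$. These conditions say that $e^{tw}\xi(t)\in Y$ and that $\xi(\infty)\in X$.
\end{proof}

Let $X(\varrho)=X\cap\{|\xi|<\varrho\}$ and $M_t(Q)=\Psi(h^{-1}(t\cdot Q))$. We obtain local biholomorphisms
\[
\iota_t=\pi\circ e^{tw}\circ\Theta_t^{-1}:X(e^{\varepsilon_0t})\to M_B .
\]

\begin{lem}\label{sandwich}
The following hold for $t\gg0$.
\begin{enumerate}
\item[(i)] If $\varepsilon$ is small, $\iota_t$ is injective on $X(e^{\varepsilon t})$.
\item[(ii)] Given $\varepsilon$, we have $M_t(Q)\subset\iota_tX(e^{\varepsilon t})$ for a small ball $Q$ around $a$.
\item[(iii)] Given $Q$, we have $\iota_tX(e^{\varepsilon t})\subset M_t(Q)$ for small $\varepsilon$.
\end{enumerate}
\end{lem}

\begin{proof}
By Proposition \ref{flow}, it suffices to prove the same statements for the restriction of $\pi$ to $\{y\in Y:|e^{-tw}y|<e^{\varepsilon t}\}$. In each case, take a sequence of counterexamples with $t\to\infty$, and a nonprincipal ultrafilter $\CU$.

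In (iii) we have $\varepsilon\to0$. The points $\pi(y)$ then converge to a point of $B_a$, so $t^{-1}\cdot h\to a$ by Proposition \ref{han}. This is a contradiction.

In (ii) we have $t^{-1}\cdot h\to a$. We get an $\CO_\CU$-point of $M_B$ whose reduction to $K_\CU$ lies in $B_a$. That reduction has a unique lift to the domain of Lemma \ref{model}(i). Since $\pi$ is \'etale and $\CO_\CU$ is henselian, the lift extends uniquely to an $\CO_\CU$-point of $Y$ over the given one. Existence of this point gives (ii), and its uniqueness gives (i).
\end{proof}

Choose in turn $\varepsilon$, $Q$, $\varepsilon'$ and $Q'$ so that, for $t\gg0$, the map $\iota_t$ is injective on $X(e^{\varepsilon t})$ and
\begin{equation}\label{chain}
M_t(Q')\subset\iota_tX(e^{\varepsilon't})\subset M_t(Q)\subset\iota_tX(e^{\varepsilon t}).
\end{equation}
By semialgebraic triviality, the inclusions $h^{-1}(Q')\subset h^{-1}(Q)$ for small balls, and $X(\varrho)\subset X$ for large $\varrho$, are homotopy equivalences. They also induce isomorphisms on intersection cohomology and on Borel--Moore homology. So the composite of any two consecutive inclusions in (\ref{chain}) has these properties, and therefore each inclusion has them. The same follows for
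\[
\varphi:h^{-1}(Q)\to X,\qquad\varphi(x)=\iota_t^{-1}\Psi(t\cdot x).
\]
Here we use the topological invariance of intersection cohomology \cite{GM}. The maps $\varphi$ for different large $t$ are isotopic.

As $h^{-1}(Q)$ retracts onto $h^{-1}(a)$, this proves Theorem \ref{main}(i). The variety $X$ is normal of dimension $2r$ because $M_B$ is; see Section \ref{descent}. For $a=0$ we may take $Y=M_B$, $w=0$ and $\delta=0$, so that $\iota_t$ is the inclusion.

\subsection{A degeneration}\label{degeneration}
The Zariski closure $\BT$ of $\{e^{tw}\}$ is a torus acting on $X$. Choose a rational cocharacter $w'$ of $\BT$ with $|w'-w|<\min(\varepsilon',\kappa)$, and an integer $q>0$ with $qw'$ integral. Let $\CY\subset\BC^N\times\BC$ be the closure of
\[
\{(\xi,\tau):\tau\neq0,\ \tau^{-qw'}\xi\in Y\}.
\]
Apply Proposition \ref{flow} with $t=-q\log|\tau|$. It shows that $\tau^{qw'}\Theta(\tau^{-qw'}\xi)\to\xi$ locally uniformly as $\tau\to0$. So this map extends holomorphically over $\tau=0$, and identifies $\CY$ with $X\times\BC$ near the central fiber.

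In particular the central fiber is $X$, and the nearby cycles of $\IC_Y$ and of the dualizing complex of $Y$ are the corresponding complexes on $X$. For small $\tau>0$, the resulting map $X(\varrho)\to\CY_\tau\to M_B$ is
\begin{equation}\label{nearby}
\xi\mapsto\iota_t\big(e^{t(w'-w)}\xi\big).
\end{equation}
By (\ref{chain}) it is isotopic to $\iota_t$ inside $M_t(Q)$.

\section{Perverse filtrations and nearby cycles}

In this section we complete the proof of Theorem \ref{main}, still assuming Theorem \ref{structure}. We use coefficients in $\overline\BQ_\ell$.

\subsection{A Galois action over the Hitchin base}
Let $\CD=\omega(-2r)[-4r]$, where $\omega$ is the dualizing complex, so that there is a perfect pairing $\IC\otimes\IC\to\CD$. The letter $\CF$ will denote either $\IC$ or $\CD$, on any of $M_B$, $\MD$ and $X_b$. Fix a ball $A^\circ\subset A$ centered at $0$ and stable under scaling by $t\leq1$. For $b\in A^\circ$, Section 2 gives an isomorphism
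\begin{equation}\label{stalk}
\varphi^*:H^*(X_b,\CF)\xrightarrow{\ \sim\ }\mathcal H^*(Rh_*\CF)_b .
\end{equation}

\begin{prop}\label{galois}
Given finitely many points $b\in A^\circ$, there is a finitely generated field $k\subset\BC$, over which the $X_b$ are defined, with the following property. Every $\sigma\in\mathrm{Aut}(\BC/k)$ induces automorphisms $\Phi$ of the complexes $Rh_*\CF|_{A^\circ}$, compatible with the pairing, and (\ref{stalk}) intertwines $\sigma$ and $\Phi$ at the given points.
\end{prop}

\begin{proof}
For each given point choose a ball $Q\Subset A^\circ$ and a degeneration $\CY$ as in Section \ref{degeneration}, with a common $q$. By compactness we may take $w'$ so close to $w$ that $h^\an\circ\pi$ maps $\{|x_i|\leq e^{w_i'}\}\subset Y^\an$ into $Q$. Let $k$ be a finitely generated field of definition for $M_B$ and for these data. We put $\tau=e^{-t/q}$.

\emph{Models.} For large $l$, consider the closure of $M_B\times\mathbb G_m$ under the embedding $(y,\tau)\mapsto(\tau^ly,\tau)$ into affine space. By a \emph{model} $\CX$ we mean a blow-up of this $k$-variety in an ideal containing a power of $\tau$. Let $Z$ be the inverse limit of the Zariski spaces of the central fibers $\CX_0$. Let $\mathbf Z$ be the inverse limit of the subsets $\{0\leq\tau\leq e^{-1/q}\}\subset\CX(\BC)$, with the classical topology. Thus
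\[
\mathbf Z=\big(M_B\times[1,\infty)\big)\sqcup\mathbf Z_0,\qquad\mathbf Z_0=\varprojlim\CX_0(\BC).
\]

There are continuous maps $\mathbf Z_0\to Z\to M_{B,k}^\an$. The second is the usual map from a Zariski--Riemann space to a Berkovich space, normalized by $|\tau|=e^{-1/q}$. For $f\in k[M_B]$ and integers $i$ and $j>0$, the function $\tau^if^j$ extends to a morphism from some model to $\mathbb P^1$. So either it or its inverse is bounded near a given point of $\mathbf Z_0$. It follows that a net in $M_B\times[1,\infty)$ tending to a point of $\mathbf Z_0$ converges to the image of that point in $M_{B,k}^\an$.

By Proposition \ref{han}, the maps $t^{-1}\cdot h\Psi^{-1}$ and $h^\an$ therefore combine, together with $\tau$, to a continuous map
\[
\mathbf h:\mathbf Z\to A\times[0,e^{-1/q}].
\]
For $l$ large it is proper over $A^\circ\times[0,e^{-1/q}]$, by (\ref{size}).

\emph{The action.} Push $\CF$ forward from $M_B\times[1,\infty)$ to $\mathbf Z$, and let $\CN$ be the restriction to $\mathbf Z_0$. Over $\tau>0$, scaling identifies $\mathbf h$ with the product of $h$ and an interval. Proper base change gives
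\begin{equation}\label{compare}
R\mathbf h_*\CN\simeq Rh_*\CF\qquad\text{on }A^\circ .
\end{equation}
It also shows that the direct image of $\CN$ on any $\CX_0(\BC)$ is the nearby cycle complex $\psi\CF$.

A quasi-compact open set $O\subset Z$ comes from an open set $O_\CX$ in the central fiber of some model. By the comparison theorems for \'etale cohomology and nearby cycles \cite[Expos\'e XIV]{SGA7}, the derived sections of $\CN$ over the preimage of $O$ are
\[
R\Gamma_{\text{\'et}}(O_\CX\otimes_k\BC,\psi\CF).
\]
Let $\sigma$ act on Puiseux series in $\tau$ through their coefficients. It then acts on these complexes, functorially in $\CX$ and $O$, and compatibly with products. The sets $O$ form a basis of $Z$ stable under intersection, so $\sigma$ acts on the direct image of $\CN$ on $Z$. Since $\mathbf h|_{\mathbf Z_0}$ factors through $Z$, (\ref{compare}) gives $\Phi$.

\emph{The stalks.} Fix one of the given points $b$. For $l$ large, $\pi$ extends to a morphism from $\CY$ to the first model. The Zariski--Riemann space of $\CY$ is quasi-compact, and by the choice of $w'$ it maps into the preimage of $Q$ in $Z$. So it maps into a quasi-compact open subset $O$ of that preimage. After a blow-up $\CY'\to\CY$ in the central fiber, we get a $k$-morphism $\CY'\to\CX$ sending $\CY'_0$ into $O_\CX$. This gives a $\sigma$-equivariant map
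\[
H^*(Q,Rh_*\CF)\to H^*(O_\CX,\psi\CF)\to H^*(\CY_0',\psi\CF)=H^*(\CY_0,\psi\CF)=H^*(X_b,\CF).
\]
The last identification is equivariant because it is the canonical one on the nonsingular locus, which determines it. In the classical topology, the composite followed by restriction to $X_b(\varrho)$ is the pullback along (\ref{nearby}). Hence the composite is inverse to (\ref{stalk}).
\end{proof}

\subsection{A lower bound for weights}

\begin{lem}\label{bound}
Let $S\subset A$ be an irreducible locally closed subvariety of codimension $c$. For $b$ in a subset of $S$ which is dense in the classical topology, all weights of $\IH^m(X_b)$ are at least $2m-2c$.
\end{lem}

\begin{proof}
After shrinking $S$, it is nonsingular and immersed in $A_n$, and the normalized reduced spectral curves $\Sigma_b$ form a smooth family with constant multiplicities. Differentiate the class $[\lambda]\in H^1(\Sigma_b,\BC)$ along a nonzero tangent vector of $S$. The derivative is represented by the contraction of $d\lambda$ with the velocity of $\Sigma_b\to T^*C$. This is a holomorphic $1$-form, and it is nonzero because the curve moves. So its real part has a nonzero class.

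Thus the real periods of $\lambda$ locally define an immersion of $S$. For a dense set of $b$, some $2\dim S$ of them are linearly independent over $\BQ$. For such $b$, Theorem \ref{structure}(iii) gives $2\dim S$ homogeneous units $y_j$ on $X_b$ with independent degrees. They transform by independent characters of $\BT$. Choose a subtorus $\BT'$ on which these characters define an isogeny, and put $X'=\{y_j=1\text{ for all }j\}$. Then $\BT'\times X'\to X_b$ is a finite \'etale cover, and $X'$ is affine of dimension $2c$. Hence
\[
\IH^m(X_b)\subset\bigoplus_{j\leq2c}H^{m-j}(\BT')\otimes\IH^j(X').
\]
The weights of $\IH^j(X')$ are at least $j$. So the $j$-th summand has weights at least $2(m-j)+j\geq2m-2c$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
Choose $A^\circ$ containing $a$, and put
\[
\CP_i={}^p\mathcal H^{i+r}(Rh_*\IC)|_{A^\circ}.
\]
By the decomposition theorem \cite{BBD}, the $i$-th perverse graded piece of $\mathcal H^m(Rh_*\IC)_b$ is $\mathcal H^{m-i-r}(\CP_i)_b$.

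Fix an algebraic Whitney stratification of $A$ adapted to $Rh_*\IC$. In each connected component of each stratum of $A^\circ$, choose a point as in Lemma \ref{bound}. Apply Proposition \ref{galois} to these finitely many points, to $a$, and to a point $b_0$ near which $h$ has a holomorphic section.

Let $\sigma$ lift a geometric Frobenius element at a sufficiently general closed point of an integral model of $k$. On the cohomology groups of our finitely many varieties, $W_j$ is then the sum of the generalized eigenspaces of $\sigma$ with eigenvalues of weight at most $j$; see \cite{De} and \cite[Section 6]{BBD}. Since $\mathrm{End}(\CP_i)$ is finite dimensional, $\CP_i$ is the direct sum of the generalized eigensheaves $\CP_{i,\beta}$ of $\Phi$.

\medskip
\noindent\textbf{Claim.} If $\CP_{i,\beta}\neq0$, then $\beta$ has weight $\wt(\beta)=2i$.

\begin{proof}[Proof of Claim]
Take a component of a stratum which is open in the support of $\CP_{i,\beta}$. Let $c$ be its codimension and $b$ its chosen point. The stalk of $\CP_{i,\beta}$ at $b$ is nonzero in degree $c-r$. So $\beta$ is an eigenvalue of $\sigma$ on $\IH^{i+c}(X_b)$, and Lemma \ref{bound} gives
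\begin{equation}\label{lower}
\wt(\beta)\geq2i .
\end{equation}

By adjunction, the morphisms $Rh_*\CD\to\overline\BQ_\ell[-2r]$ on $A^\circ$ form the line $H^0(h^{-1}(A^\circ))$, spanned by the trace map. So $\Phi$ multiplies the trace by a scalar $\mu$. A local section of $h$ shows that the trace is nonzero on the stalk at $b_0$. Hence $\mu$ is an eigenvalue of $\sigma$ on $H^{\mathrm{BM}}_{2r}(X_{b_0})(-2r)$, and $\wt(\mu)\leq4r$.

The pairing followed by the trace gives Verdier duality between $\CP_i$ and $\CP_{2r-i}$. Therefore $\CP_{2r-i,\mu/\beta}\neq0$. Applying (\ref{lower}) to this sheaf gives $\wt(\mu)-\wt(\beta)\geq4r-2i$, so $\wt(\beta)\leq2i$.
\end{proof}

By the claim, the perverse filtration on $\IH^m(X_a)$ is stable under $\sigma$, and its $i$-th graded piece is pure of weight $2i$. Thus $P_k=W_{2k}=W_{2k+1}$. Both filtrations and $\varphi^*$ are defined over $\BQ$, so the equality holds rationally. \qed

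\section{Stokes data and the Euler field}

It remains to prove Theorem \ref{structure}. We first treat framed local systems of rank $n$ on a punctured curve, where everything is nonsingular. We then pass to $G$ and to the quotient.

We fix $a$. From now on $i,j$ index the \emph{sheets}, that is, the distinct forms $\lambda_i$. They have multiplicities $m_i$, and local primitives $f_i$ with $df_i=-2\re\lambda_i$. A \emph{root} is a difference $\alpha=f_i-f_j$ with $i\neq j$.

\subsection{A decomposition of the curve}
In polar coordinates $(s,\vartheta)$ at a point $p\in C$, each root has a Puiseux expansion
\[
\alpha-\alpha(p)=c\,s^\nu\cos(\nu\vartheta+\vartheta_0)+o(s^\nu),\qquad c\neq0,
\]
with $\nu=1$ if $p\notin\Delta$. We call $\nu$ the \emph{order} of $\alpha$. A direction at $p$ is \emph{generic} if none of these leading terms vanishes. We use the hyperbolic metric, and Klein charts in which geodesics are straight. A geodesic segment is \emph{transverse} if its interior avoids $\Delta$ and its direction is generic at each of its points. Every root is strictly monotone on a transverse segment.

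\begin{lem}\label{cells}
There is a decomposition of $C$ into convex polygons, with vertex set $V\supset\Delta$, with the following properties. In a suitable chart, each face is a trapezoid with vertical parallel sides, one of which may be a point. Its sides and all its vertical segments are transverse. In each corner of a face, no leading term changes sign twice.
\end{lem}

\begin{proof}
Given a direction at $p\in\Delta$, a general choice of the vertical makes the vertical derivative of every root nonzero in a small sector around that direction. So $p$ has a neighborhood made of thin triangles with vertex $p$, each of which has the stated properties. Any point outside $\Delta$ is interior to a small triangle avoiding $\Delta$, whose sides and vertical segments are transverse.

Take a finite cover by such triangles, with those at $\Delta$ listed first. Remove from each triangle the earlier ones, and cut what remains along the vertical lines through its vertices. Finally, subdivide the sides at all vertices of adjacent pieces. The last condition is automatic outside $\Delta$, because the angles are at most $\pi$.
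\end{proof}

A root varies in the same sense on the two vertical sides of a face. So it has only one local maximum on the boundary, and we obtain:
\begin{enumerate}
\item[($*$)] On an edge or a face, each root attains its maximum at exactly one point. This is the only vertex of the cell from which the root decreases along every edge of the cell.
\end{enumerate}

\begin{lem}\label{face}
After a field extension, a spectral norm of type $a$ on the interior of a face has a split basis over the whole interior.
\end{lem}

\begin{proof}
Fix the $f_i$ on the face. For a compact subset $E$, let $O(E)$ be the ring of block matrices $u$ with $|u_{ij}|\exp\max_E(f_i-f_j)\leq1$. Two split bases over a connected set $E$ differ by a unit of $O(E)$.

Suppose that $E\cap E'$ is a vertical segment of positive length, and that for each root the maximum on $E\cap E'$ equals the maximum on $E$ or on $E'$. We claim that split bases over $E$ and $E'$ can be glued. Each block of an element of $O(E\cap E')$ lies in $O(E)$ or in $O(E')$. Measure matrices by the norm obtained from the averages of the $f_i$ over $E\cap E'$. Off-diagonal blocks then have norm $<1$. So a unit is a block diagonal isometry times $1+x$, with $\|x\|<1$. Write $x=x_1+x_2$ by distributing its blocks between $O(E)$ and $O(E')$. Then
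\[
(1+x_1)^{-1}(1+x)(1+x_2)^{-1}=1+x',\qquad\|x'\|\leq\|x\|^2 .
\]
Iterating gives $O(E\cap E')^\times=O(E)^\times O(E')^\times$, which proves the claim.

By gluing overlapping intervals, we get a split basis over any compact vertical segment in the interior. It is split near each interior point of the segment, since it differs from a local split basis by a matrix whose off-diagonal blocks have norm $<1$ there.

Now exhaust the interior of the face by compact trapezoids with transverse tops and bottoms. Each is a union of thin vertical slabs over which split bases exist. The maximum of a root on a vertical segment is attained always on the top, or always on the bottom, so it varies monotonically. Hence the slabs can be glued one at a time.

The bases over the successive trapezoids are all split at one fixed point, so they differ by bounded matrices. They therefore have a limit over the ultrapower of the field, formed from bounded sequences modulo those tending to zero. This limit is split everywhere.
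\end{proof}

\subsection{Framed local systems}
Let $\Loc$ be the variety of rank $n$ local systems on $C\setminus V$ with a flat frame in every corner of every face. It is a product of copies of $\GL_n$.

For each face $F$ fix primitives $f_i$, and give $L_F=\bigoplus\BC^{m_i}$ the corresponding norms $|\cdot|_z$, $z\in F$. Orient the edges. We consider three kinds of affinoid domains in $\GL_n^\an$:
\begin{itemize}
\item $G_F$ consists of the automorphisms of $L_F$ that are isometric at all $z\in F$;
\item for an edge $e$ with $F$ on its left and $F'$ on its right, $G_e$ consists of the maps $u_e:L_F\to L_{F'}$ that are isometric at all $z\in e$;
\item for a corner $c=(v,F)$, $G_c$ consists of the isometries from the standard normed space to $(L_F,|\cdot|_v)$.
\end{itemize}
Each is defined by upper bounds on the entries and a value of $|\det|$. After rescaling the entries by powers of $T$, each becomes the generic fiber of a smooth affine formal scheme over the valuation ring $K^\circ$. The group $\prod G_F$ acts on
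\[
\BY=\prod_eG_e\times\prod_cG_c,
\]
and gluing defines an invariant morphism $\BY\to\Loc^\an$.

\begin{prop}\label{framed}
The quotient $\BU=\BY/\prod G_F$ is an affinoid domain in $\Loc^\an$, whose reduction $\overline\BU$ is the quotient of the reductions. A point lies in $\BU$ if and only if, over some valued field, its local system has a spectral norm of type $a$ whose limit in each corner is the standard norm of the frame.
\end{prop}

\begin{proof}
\emph{The special fiber.} A generic direction at a vertex orders the sheets: $i<j$ if $f_i-f_j$ decreases in that direction. Reduce an element of $G_F$ or $G_e$ with respect to the norm at a vertex $v$. Its $(i,j)$ block survives exactly when $f_i-f_j$ is maximal at $v$. By ($*$), the special fiber of $G_F$ or $G_e$ consists of tuples of invertible matrices, one for each vertex of the cell, with the same diagonal blocks. The matrix at $v$ is block triangular for each edge of the cell at $v$.

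In particular $\prod G_F$ acts freely on the formal model of $\prod G_c$. The quotient $\overline\BU$ of the special fibers parameterizes the following data.
\begin{enumerate}
\item[(a)] For each corner, two filtrations of $\BC^n$ induced by a single grading with pieces of dimensions $m_i$, using the orders given by its two sides.
\item[(b)] For each pair of adjacent corners at a vertex, an automorphism of $\BC^n$ matching the filtrations of their common side.
\item[(c)] For each face, compatible identifications between the graded spaces of its corners. For each edge, the maps (b) at its two ends must induce the same map of graded spaces.
\end{enumerate}

\emph{The special fiber is affine.} Forgetting (c) is an affine morphism. So it suffices to show that the variety $\mathrm{St}_v$ of data (a) and (b) at one vertex is affine. The map from $\mathrm{St}_v$ to the flag variety of one filtration is affine. Indeed, the second filtration in a corner ranges over an affine space, the maps (b) range over $\GL_n$, and closing up the circle is a closed condition. We will lift this map to the affine variety of gradings of $\BC^n$. The lift is then also affine, and so is $\mathrm{St}_v$.

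Unroll the circle of directions using (b). By the last condition of Lemma \ref{cells}, we get a well-defined filtration of a fixed vector space for each generic $\vartheta\in\BR$. Near any $\vartheta$ these filtrations are induced by one grading.

Consider three filtrations such that the first two have a common splitting, the last two have one, and no pair of indices changes order twice. Then all three have a common splitting. This is because the unipotent radicals for the three orders satisfy $N_2=(N_1\cap N_2)(N_2\cap N_3)$.

Now let $\nu$ be the smallest order of a root, and group the sheets whose differences have order $>\nu$. The groups are intervals in every generic ordering, so they index coarser filtrations. Between $\vartheta$ and $\vartheta+\pi/\nu$, each pair of groups changes order exactly once. By the previous paragraph, the coarse filtrations at these two angles are opposite, which splits the first of them. Each graded piece of the coarse filtration inherits a family of filtrations of the same kind, with fewer sheets. By induction we obtain a splitting of the filtration at $\vartheta$, depending algebraically on the data.

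\emph{The generic fiber.} Modulo any power of $T$, the quotient is a smooth algebraic space. It is a thickening of $\overline\BU$, so it is affine. In the limit we get a smooth affine formal scheme, whose ring is the ring of invariants. Invariants commute with extension of scalars to $K$, so this defines an affinoid $\BU$ over $\BC$ with reduction $\overline\BU$.

It has the same dimension as $\Loc$. An isomorphism between the framed local systems of two points of $\BY$ is isometric at every vertex of every face. By ($*$) it lies in $\prod G_F$. So $\BU\to\Loc^\an$ is injective, and it is an affinoid domain by (C).

Finally, at an interior point of $e$ the off-diagonal blocks of $u_e$ have norm $<1$. So $u_e$ is isometric near that point, and a point of $\BY$ gives a spectral norm on $C\setminus V$. The converse is Lemma \ref{face}.
\end{proof}

\subsection{Proof of Theorem \ref{structure}(i)}\label{descent}
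Let $\Rep$ be the variety of twisted $G$-local systems over $M_B$, with a frame at each vertex. It is a closed subvariety of $\Loc$. Namely, the transition maps between adjacent corners are the identity, except for one at $x_0$ which accounts for $\zeta$, and the parallel transports $g_e$ along the edges lie in $G$. The group $H=G^V$ acts, with $\Rep\git H=M_B$.

By \cite{HSS}, the scheme $\mathrm{Hom}(\pi_1(C),G_{\mathrm{ad}})$ is a complete intersection with rational singularities. Since $\Rep$ is smooth over it, $\Rep$ and $M_B$ are normal, and hence irreducible.

Put $U=\BU\cap\Rep^\an$. This is a normal affinoid domain in $\Rep^\an$, stable under the integral points of $H$. It maps into $B_a$ by Proposition \ref{han}. It maps onto $B_a$ by Proposition \ref{wkb}, if we choose at each vertex a frame in the harmonic $G_c$-reduction. By (B), the spectrum of $\CO(U)^H$ is a normal affinoid mapping onto $B_a$. Each of its components has dimension at least $2r$, because $\Rep\to M_B$ is generically smooth. By (C), the following lemma shows that $B_a$ is an affinoid domain with
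\begin{equation}\label{invariants}
\CO(B_a)=\CO(U)^H .
\end{equation}

\begin{lem}
If $g,g'\in U(K)$ have the same image in $M_B$, then $f(g)=f(g')$ for all $f\in\CO(U)^H$.
\end{lem}

\begin{proof}
Fix a maximal torus $T_H\subset H$ defined over $\BC$.

We first reduce to closed orbits. There is a cocharacter $\chi$ over $K$ such that $\lim_{s\to0}\chi(s)g$ exists and has a closed orbit. We may conjugate $\chi$ inside its parabolic subgroup $P$, and $H(K)=P(K)H(K^\circ)$. So after moving $g$ by $H(K^\circ)$, we may assume that $\chi$ is a cocharacter of $T_H$.

The weight filtrations of $\chi$ at the vertices give a filtration $L_\bullet$ of the local system of $g$. The local system of $\chi(s)g$ is its Rees deformation: the quotient of $\bigoplus L_k$ that identifies $x\in L_k$, viewed in $L_{k+1}$, with $sx$ in $L_k$. For $|s|\leq1$, the quotient norm is spectral of type $a$, as one sees in the adapted bases of Lemma \ref{sub}. Its limits at the vertices are the standard norms. Thus $s\mapsto\chi(s)g$ maps the closed unit disc into $U$. The function $f(\chi(s)g)$ is constant for $|s|=1$, and hence on the disc.

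We may therefore assume that $g$ and $g'$ lie in one orbit. By the Cartan decomposition $H(K)=H(K^\circ)T_H(K)H(K^\circ)$, we may assume that $g'=zg$ with $z\in T_H(K)$. We then have two spectral norms on one local system. Take their weighted geometric mean in a common orthogonal basis. This operation is independent of the basis and continuous in the two norms, and by Lemma \ref{two} it gives a spectral norm of type $a$.

Hence $z'g\in U$ for every point $z'$ of $T_{H,K}^\an$ such that $\log|z'|$ lies on the segment from $0$ to $\log|z|$. These points form a connected set. On the analytic domain $\{z':z'g\in U\}$, the function $f(z'g)$ has zero differential by invariance. So it is constant on connected components, and $f(g)=f(g')$.
\end{proof}

\subsection{Proof of Theorem \ref{structure}(ii) and (iii)}
Lift the dual graph of the decomposition to the spectral curve. The lifted graph has vertices $(F,i)$ and edges $(e,i)$. For an integral $1$-cycle $\gamma$ on it, consider the function
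\[
\prod_{e,i}\det\big((u_e)_{ii}\big)^{\gamma(e,i)}
\]
on $\BY$. In the special fiber the diagonal blocks multiply, so the leading term of this function is invariant under $\prod G_F$. It is thus a homogeneous unit on $\overline\BU$, independent of the frames. By (B), applied to the group of changes of frame, it lifts to a unit $y_\gamma\in\CO(\BU)$ independent of the frames. We may view $y_\gamma$ as a function on $\prod G_e$ invariant under $\prod G_F$.

If $\gamma$ is a loop on a component of multiplicity $m_i$, then $\log|y_\gamma|$ is the constant $\pm m_i\int_\gamma df_i$. Every loop on the normalized spectral curve is homologous to such a loop. Restricting $y_\gamma$ to $U$ and using (\ref{invariants}) proves (iii).

For an edge $e$ from $v$ to $v'$, put $c(e,i)=f_i(v')-f_i(v)$. The signed sum of these numbers around a face is zero, so $c$ is a real $1$-cycle on the lifted graph. Write $c=\sum c_k\gamma_k$ with $c_k\in\BR$ and $\gamma_k$ integral. Define matrices $\xi_e$ by
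\[
\sum_kc_k\,d\log y_{\gamma_k}=\sum_e\tr\big(\xi_e\,u_e^{-1}du_e\big).
\]
The left side is invariant, so $\xi_e$ descends to $\BU$ as a flat endomorphism of the local system along $e$. It also vanishes on the orbits of $G_F$, so
\begin{equation}\label{cocycle}
\sum_{e\subset\partial F}\pm\,\xi_e=0\qquad\text{for every face }F,
\end{equation}
with signs given by the orientation of $\partial F$.

Choose a $G$-equivariant projection $\mathrm{pr}:\mathfrak{gl}_n\to\mathfrak g$ over $\BC$. On $U$, write $\xi_e$ in the frame at $v$, and set
\[
\delta g_e=g_e\,\mathrm{pr}(\xi_e).
\]
By (\ref{cocycle}), this preserves the relations given by the faces, which define $\Rep$. So $\delta$ is a continuous $H$-invariant derivation of $\CO(U)$. By (\ref{invariants}) and (B), it remains to show that it is an Euler field of $\CO(U)$.

Let $w_{e,k}$ be the sum of the $k$ largest numbers $c(e,i)$, counted with multiplicities $m_i$. On $U$ the matrix $\Lambda^kg_e$ has norm $e^{w_{e,k}}$.

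\begin{lem}\label{minors}
Every entry $x$ of $\Lambda^kg_e$ satisfies $\deg(\delta x-w_{e,k}x)<w_{e,k}$ on $U$.
\end{lem}

\begin{proof}
Since $U$ is compact, we may check the strict inequality at each point, over a valued field. Let $O_v$ and $O_{v'}$ be the lattices of flat endomorphisms along $e$ with norm at most $1$ at $v$ and at $v'$. Under the trace form, the dual of $O_v\cap O_{v'}$ is $O_v+O_{v'}$. Call an endomorphism \emph{small} if it lies in the maximal ideal times $O_v+O_{v'}$. The projection $\mathrm{pr}$ preserves both lattices, and hence preserves smallness.

The lattice $O_v\cap O_{v'}$ is the tangent lattice of the smooth formal model of $G_e$. From the leading terms of the $y_\gamma$ we get
\begin{equation}\label{congruence}
\tr(\xi_e\eta)\equiv\sum_ic(e,i)\tr(\eta_{ii}),\qquad\eta\in O_v\cap O_{v'},
\end{equation}
modulo the maximal ideal. The numbers $c(e,i)$ are distinct. So the right side is the same in every basis orthogonal for both norms, if we group its vectors by the ratio of the two norms.

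The Cartan decomposition in $G$ gives such a basis. After integral changes of $G$-frames at $v$ and $v'$, the matrix $g_e$ lies in a maximal torus of $G$, which we may take to be diagonal. The real diagonal matrix $\log|g_e|$ lies in $\mathfrak g$, and has entries $c(e,i)$. By (\ref{congruence}), $\xi_e-\log|g_e|$ is small, and hence so is $\mathrm{pr}(\xi_e)-\log|g_e|$. Therefore
\[
\delta g_e=g_e\log|g_e|+g_es+s'g_e,
\]
where all entries of $s$ and $s'$ have absolute value $<1$. On $\Lambda^kg_e$, the first term multiplies each diagonal entry by the logarithm of its absolute value. The other two contribute terms of norm $<e^{w_{e,k}}$. This proves the lemma.
\end{proof}

The reductions of the matrices $\Lambda^kg_e$, in degrees $w_{e,k}$, determine the filtrations at both ends of $e$ and the identification of their graded spaces. Indeed, when $k$ is the total size of the first few blocks, the reduction has rank one and gives one step of each filtration. The reduction for $k+1$ is its tensor product with the identification on the next graded piece.

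So these reductions determine the data (a) and (c) in the proof of Proposition \ref{framed}, while the data (b) are constant on $U$. The map $\Spec\gr\CO(U)\to\overline\BU$ is finite by (A). Hence $\gr\CO(U)$ is quasi-finite over the subalgebra generated by these reduced minors. As $\gr\CO(U)$ is reduced and of characteristic zero, a derivation which kills them all is zero.

Finally, choose generators $x_j$ of $\CO(U)$ as in (A), and put
\[
\epsilon=\max\big(0,\ \max_j(\deg\delta x_j-\deg x_j)\big).
\]
Then $\delta$ raises degrees by at most $\epsilon$, and induces a derivation $\bar\delta$ of degree $\epsilon$ on $\gr\CO(U)$. If $\epsilon>0$, then $\bar\delta$ is nonzero, but it kills the reduced minors by Lemma \ref{minors}. This is impossible, so $\epsilon=0$. The same lemma now shows that $\bar\delta$ agrees with the grading derivation on the reduced minors, and hence everywhere. Thus $\delta$ is an Euler field. This completes the proof of Theorem \ref{structure}, and with it that of Theorem \ref{main}. \qed

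\begin{thebibliography}{99}

\bibitem{BBD} A. Beilinson, J. Bernstein, and P. Deligne, \emph{Faisceaux pervers}, Ast\'erisque 100 (1982).

\bibitem{BK} R. Bezrukavnikov and M. Kapranov, \emph{Microlocal sheaves and quiver varieties}, arXiv:1506.07050.

\bibitem{BGR} S. Bosch, U. G\"untzer, and R. Remmert, \emph{Non-Archimedean analysis}, Springer, 1984.

\bibitem{dCHM} M. A. de Cataldo, T. Hausel, and L. Migliorini, \emph{Topology of Hitchin systems and Hodge theory of character varieties: the case $A_1$}, Ann. of Math. 175 (2012).

\bibitem{DMS} Z. Dancso, M. McBreen, and V. Shende, \emph{Deletion-contraction triangles for Hausel--Proudfoot varieties}, arXiv:1910.00979.

\bibitem{De} P. Deligne, \emph{Poids dans la cohomologie des vari\'et\'es alg\'ebriques}, Proc. ICM, Vancouver, 1974.

\bibitem{SGA7} P. Deligne and N. Katz, \emph{Groupes de monodromie en g\'eom\'etrie alg\'ebrique II}, Lecture Notes in Math. 340, 1973.

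\bibitem{Fa} G. Faltings, \emph{Stable $G$-bundles and projective connections}, J. Algebraic Geom. 2 (1993).

\bibitem{GO} O. Garc\'ia-Prada and A. Oliveira, \emph{Connectedness of Higgs bundle moduli for complex reductive Lie groups}, Asian J. Math. 21 (2017).

\bibitem{Go} W. Goldman, \emph{Invariant functions on Lie groups and Hamiltonian flows of surface group representations}, Invent. Math. 85 (1986).

\bibitem{GM} M. Goresky and R. MacPherson, \emph{Intersection homology II}, Invent. Math. 72 (1983).

\bibitem{HMMS} T. Hausel, A. Mellit, A. Minets, and O. Schiffmann, \emph{$P=W$ via $\mathcal H_2$}, preprint, 2022.

\bibitem{HSS} H.-C. Herbig, G. Schwarz, and C. Seaton, \emph{When does the zero fiber of the moment map have rational singularities?}, Geom. Topol. 28 (2024).

\bibitem{HS1} P. Huang and T. Su, \emph{The geometric $P=W$ conjecture for reductive groups}, arXiv:2612.20976.

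\bibitem{HS2} P. Huang and T. Su, \emph{Trace coordinates at infinity and the geometric $P=W$ conjecture}, arXiv:2612.26816.

\bibitem{Hu} R. Huber, \emph{\'Etale cohomology of rigid analytic varieties and adic spaces}, Vieweg, 1996.

\bibitem{Jo} M. Jonsson, \emph{Degenerations of amoebae and Berkovich spaces}, Math. Ann. 364 (2016).

\bibitem{KNPS} L. Katzarkov, A. Noll, P. Pandit, and C. Simpson, \emph{Harmonic maps to buildings and singular perturbation theory}, arXiv:1311.7101.

\bibitem{MS} D. Maulik and J. Shen, \emph{The $P=W$ conjecture for $\mathrm{GL}_n$}, Ann. of Math. 200 (2024).

\bibitem{MSY} D. Maulik, J. Shen, and Q. Yin, \emph{Perverse filtrations and Fourier transforms}, Acta Math. 234 (2025).

\bibitem{Mo} T. Mochizuki, \emph{Asymptotic behaviour of certain families of harmonic bundles on Riemann surfaces}, J. Topol. 9 (2016).

\bibitem{Ngo} B. C. Ng\^o, \emph{Le lemme fondamental pour les alg\`ebres de Lie}, Publ. Math. IH\'ES 111 (2010).

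\bibitem{OAI} OpenAI, \emph{$P=W$ in composite rank for fixed determinant}, preprint, 2026, github.com/openai/math.

\bibitem{Pa} A. Parreau, \emph{Compactification d'espaces de repr\'esentations de groupes de type fini}, Math. Z. 272 (2012).

\bibitem{SS} N. Sagman and P. Smillie, \emph{Local asymptotics for Hitchin's equations and high energy harmonic maps}, arXiv:2502.01395.

\bibitem{Shen} J. Shen, \emph{Cohomology of compactified Jacobians for locally planar integral curves}, arXiv:2512.14995.

\bibitem{STZ} V. Shende, D. Treumann, and E. Zaslow, \emph{Legendrian knots and constructible sheaves}, Invent. Math. 207 (2017).

\bibitem{Si90} C. Simpson, \emph{Harmonic bundles on noncompact curves}, J. Amer. Math. Soc. 3 (1990).

\bibitem{Si94} C. Simpson, \emph{Moduli of representations of the fundamental group of a smooth projective variety II}, Publ. Math. IH\'ES 80 (1994).

\bibitem{Su} T. Su, \emph{The $P=W$ conjecture for reductive groups}, arXiv:2611.39492.

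\bibitem{Tr} M.-T. Trinh, \emph{From the Hecke category to the unipotent locus}, arXiv:2106.07444.

\end{thebibliography}

\end{document}
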